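\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Obstructions and moduli of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

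\begin{abstract}
In this article we prove Harris's conjecture on the dimension of Hilbert schemes for curves in $\PP^3$.
A component of the Hilbert scheme of smooth non-degenerate space curves of degree $d$ and genus $g$ whose image in $M_g$ has codimension at most $g-5$ is generically smooth of dimension $4d$.
More precisely, the curves which admit such an embedding with $H^1(N)\ne0$ depend on at most $2g+1$ moduli, and this bound is attained in every even genus $g\ge12$.
The proof converts an obstruction into a curve tangent to the contact distribution on the variety of point-plane flags.
Large families of such curves are foliated by families lying on ruled surfaces, where moduli can be counted directly.
We also show that when the dimension of the ambient space is unrestricted, components of excess dimension occur already in codimension at most $g/2+2$.
\end{abstract}

\setcounter{tocdepth}{2}
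\tableofcontents

\section{Introduction}

Brill--Noether theory describes the ways in which a general curve can be mapped to projective space.
Let $\cH_{d,g,r}$ be the Hilbert scheme of smooth connected non-degenerate complex curves of degree $d$ and genus $g\ge2$ in $\PP^r$.
Each of its components has dimension at least
\[
\chi(d,g,r)=(r+1)d-(r-3)(g-1),
\]
which is called the \emph{expected dimension}.
By the theorems of Griffiths--Harris \cite{GH80} and Gieseker \cite{Gie82}, a component which dominates the moduli space $M_g$ is generically smooth of this dimension.
Other components can behave very differently.
Already in $\PP^3$ they can be much too large, and they can be everywhere non-reduced \cite{Mum62}.

Harris conjectured that components of excess dimension only involve curves which are far from general (see \cite{Har09} and \cite[Ch.~1]{HM98}).
The conjecture asks for a function $\beta(g)$, growing linearly with $g$, such that every component whose image in $M_g$ has codimension at most $\beta(g)$ has the expected dimension.
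The proposed range runs up to the trigonal locus, which has codimension $g-4$; as in \cite{Kee26}, we take $\beta(g)=g-5$.
We prove this form of the conjecture for space curves.

\begin{thmalpha}\label{thm: harris}
Let $\cH$ be an irreducible component of $\cH_{d,g,3}$ whose image in $M_g$ has codimension at most $g-5$.
Then $\cH_{d,g,3}$ is generically smooth along $\cH$, and $\dim\cH=4d$.
\end{thmalpha}

Earlier results in this direction are of three kinds.
For pencils and for birational plane models, the corresponding dimension counts hold with no condition on the moduli \cite{AC81,AC83}.
For arbitrary $r$, the expected bounds on Brill--Noether loci in very small codimension were obtained by Eisenbud--Harris \cite{EH89} and Edidin \cite{Edi93}.
Finally, Sernesi \cite{Ser84} and Pareschi \cite{Par89} constructed many components with the expected number of moduli, but these constructions do not restrict the remaining components.
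A recent survey is \cite{Vog26}.

We deduce Theorem \ref{thm: harris} from a statement about individual points of the Hilbert scheme.
Obstructions to deforming $C\subset\PP^3$ lie in the first cohomology group of its normal bundle $N_C$.
Let $O_g\subset M_g$ be the closure of the set of curves which admit a non-degenerate embedding in $\PP^3$, of any degree, with $H^1(N_C)\ne0$.

\begin{thmalpha}\label{thm: obstructed}
Every irreducible component of $O_g$ either has dimension at most $2g$ or consists of curves of gonality at most three.
In particular $\dim O_g\le 2g+1$.
Equality holds for every even $g\ge12$.
\end{thmalpha}

The rest of the introduction sketches the proof and explains what changes in larger projective spaces.

\subsubsection*{Obstructions as isotropic curves}

If $H^1(N_C)\neq0$, then Serre duality provides a line bundle quotient of $N_C$ of degree at most $2g-2$.
Such a quotient selects a tangent plane at each point of $C$, and so lifts $C$ to the five-dimensional variety $F$ of point-plane flags.
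The lifted curve is tangent to the contact distribution of $F$.

Pairing a deformation of this curve with the contact form gives a section of the quotient line bundle, and there are at most $g$ independent sections.
The deformations which pair to zero are sections of a bundle of rank two and degree at most $2g-2$.
If there are many of them, Clifford's theorem forces them all to be proportional along the curve.
This is exactly what is needed to apply the Frobenius theorem.

\subsubsection*{From foliations to ruled surfaces}

The curves in a leaf of the resulting foliation sweep out a two-dimensional analytic set.
We show that its Zariski closure is a surface by counting orders of vanishing, following the method of Bost \cite{Bos01} and Bogomolov--McQuillan \cite{BM16}.
The curves have large self-intersection on this surface, which is therefore ruled.
Their moduli are then bounded by an adjunction argument, in the tradition of Hartshorne's study of such curves \cite{Hts69}.

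\subsubsection*{Larger projective spaces}

Some restriction on $r$ is needed in Theorem \ref{thm: harris}.
Keem recently found a counterexample to the conjecture with $\beta(g)=g-5$ when $r$ is unrestricted \cite[\S2.3]{Kee26}.
By letting the gonality grow with the genus, we show that the leading coefficient must change as well.

\begin{thmalpha}\label{thm: half}
For every $g\ge9$ there are $d$ and $r$ such that $\cH_{d,g,r}$ has a component of dimension greater than $\chi(d,g,r)$ whose image in $M_g$ has codimension at most $g/2+2$.
\end{thmalpha}

We do not prove any positive result for $r\ge4$.

\subsubsection*{Structure of the article}

Section \ref{sec: background} collects standard facts about curves and about the contact structure on $F$.
In Section \ref{sec: isotropic} we construct the foliation and the surfaces attached to its leaves.
Section \ref{sec: moduli} bounds the moduli of curves on rational surfaces and proves our main technical result, Theorem \ref{thm: main}.
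Theorems \ref{thm: harris}, \ref{thm: obstructed} and \ref{thm: half} are proven in Section \ref{sec: applications}, which ends with some questions.

\section{Background}\label{sec: background}

We work over $\mathbb{C}$.
Curves are smooth, connected and projective unless otherwise indicated, and $g\ge2$.

\subsection{Curves and their Hilbert schemes}

We refer to \cite{ACGH85,HM98,Ser06} for the following material.
Clifford's theorem and the Riemann--Roch theorem show that a line bundle $L$ on a curve of genus $g$ satisfies
\begin{equation}\label{eqn: clifford}
h^0(L)\le\tfrac12\deg L+1\qquad\text{whenever }0\le\deg L\le2g-2.
\end{equation}
In particular, if $h^0(L)>g$ then $\deg L>2g-2$, and $\deg L=h^0(L)+g-1$.

For $2\le k\le (g+2)/2$, the curves of gonality at most $k$ form an irreducible closed subset of $M_g$ of dimension $2g+2k-5$.
In every genus, the curves of gonality at most three form a closed subset $T_g$ of dimension at most $2g+1$.

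A cover of degree $n\ge2$ of a curve of genus $q\ge1$ has at most $2g-2-n(2q-2)$ branch points.
Counting the moduli of the base together with its branch points, such covers depend on at most
\begin{equation}\label{eqn: covers}
2g-2-n(2q-2)+3q-3\le 2g-2
\end{equation}
moduli.

The tangent space of $\cH_{d,g,r}$ at $C$ is $H^0(N_C)$.
If $H^1(N_C)=0$, then $\cH_{d,g,r}$ is smooth of dimension $\chi(d,g,r)$ at $C$.
Writing $\rho(g,r,d)=g-(r+1)(g-d+r)$ for the Brill--Noether number, we have
\begin{equation}\label{eqn: chi}
\chi(d,g,r)=3g-3+\rho(g,r,d)+\dim\PGL_{r+1}.
\end{equation}
The stabilizer in $\PGL_{r+1}$ of a non-degenerate curve acts faithfully on it, and is therefore finite.

\subsection{The contact structure on the flag variety}

Let
\[
F=\{(x,a)\in\PP^3\times(\PP^3)^\vee : a(x)=0\},
\]
and let $\Theta$ be the very ample line bundle $\cO(1,1)|_F$.
A plane through $x$ is the same thing as a one-dimensional quotient of $T_x\PP^3$.
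Thus $F$ is the bundle of line quotients of $T_{\PP^3}$, and $\Theta$ is the universal quotient.
Composing the quotient map with the differential of the projection $F\to\PP^3$ gives the \emph{contact form}
\[
\alpha=a(dx):T_F\longrightarrow\Theta.
\]
Its kernel $\cD$ has rank four.
Computed in any local trivialization of $\Theta$, the form $d\alpha$ restricts to a well-defined non-degenerate pairing $\Lambda^2\cD\to\Theta$.

\begin{Definition}
A curve $C\subset F$ is \emph{isotropic} if $T_C\subset\cD|_C$.
Its \emph{symplectic normal bundle} is
\[
\cS_C=T_C^\perp/T_C\subset N_{C/F},
\]
where $T_C^\perp$ is the orthogonal of $T_C$ in $\cD|_C$ with respect to $d\alpha$.
\end{Definition}

The bundle $\cS_C$ has rank two, and $d\alpha$ induces an isomorphism
\begin{equation}\label{eqn: det}
\det\cS_C\cong\Theta|_C.
\end{equation}
For the use of the contact form in deformation theory, see \cite{Mer97,Keb01}; we will prove the facts that we need.

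\section{Isotropic curves and their deformations}\label{sec: isotropic}

In this section we attach an isotropic curve to each obstructed space curve, and show that sufficiently large families of these isotropic curves come from surfaces.

\subsection{Short isotropic curves}

\begin{Definition}
An isotropic curve $C\subset F$ of genus $g$ is \emph{short} if $\deg\Theta|_C\le2g-2$ and the projection $C\to\PP^3$ is a non-degenerate embedding.
\end{Definition}

Since $\Theta$ is very ample, the short curves of genus $g$ form a locally closed subset $I_g$ of finite type in the Hilbert scheme of $F$.
We give it the reduced structure.
It is invariant under $\PGL_4$, and it has a moduli map $\mu:I_g\to M_g$.

\begin{Lemma}\label{lem: lift}
Let $C\subset\PP^3$ be a non-degenerate curve of genus $g$, and suppose that $N_C$ has a line bundle quotient $Q$ of degree at most $2g-2$.
Then $C$ is the projection of a short curve.
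This applies in particular when $H^1(N_C)\ne0$.
\end{Lemma}
\begin{proof}
The surjection $T_{\PP^3}|_C\to N_C\to Q$ defines a lift $C\to F$ under which $\Theta$ pulls back to $Q$.
The lift is isotropic because this surjection kills $T_C$.
If $H^1(N_C)\ne0$, then Serre duality gives a non-zero map $N_C\to K_C$, and we take $Q$ to be its image.
\end{proof}

\subsection{The foliation}\label{sec: foliation}

Let $Y$ be a smooth irreducible locally closed subvariety of $I_g$.
Let $\pi:\cC\to Y$ be the universal curve, with fibers $C_y$, and let $e:\cC\to F$ be the evaluation map.
We have $T_yY\subset H^0(N_{C_y/F})$.
Because $C_y$ is isotropic, $\alpha$ descends to a map $N_{C_y/F}\to\Theta|_{C_y}$, and we set
\[
\cK_y=\ker\big(T_yY\xrightarrow{\ \alpha\ }H^0(\Theta|_{C_y})\big).
\]
After shrinking $Y$, these spaces are the fibers of a subbundle $\cK\subset T_Y$, whose rank we denote by $k$.
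By \eqref{eqn: clifford} we have $h^0(\Theta|_{C_y})\le g$, and so
\begin{equation}\label{eqn: corank}
k\ge\dim Y-g.
\end{equation}
We keep this notation for the rest of the section.

\begin{Lemma}\label{lem: symplectic}
For every $y\in Y$ we have $\cK_y\subset H^0(\cS_{C_y})$.
\end{Lemma}
\begin{proof}
We work locally on $\cC$ and trivialize $e^*\Theta$, so that $\eta=e^*\alpha$ is an ordinary $1$-form.
Let $t$ be a nowhere vanishing vertical vector field.
Given $v\in\cK_y$, extend it to a vector field on $Y$, and lift that to a vector field $V$ on $\cC$.
The bracket $[t,V]$ is vertical, and $\eta$ kills vertical vectors because every fiber is isotropic.
Hence
\[
d\eta(t,V)=t(\eta(V))-V(\eta(t))-\eta([t,V])=t(\eta(V)).
\]
By assumption $\eta(V)$ vanishes along $C_y$, and therefore so does $d\eta(t,V)$.
These two statements say that $e_*V$ lies in $\cD$ and is orthogonal to $T_{C_y}$.
\end{proof}

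\begin{Lemma}\label{lem: rank one}
Suppose that $k\ge g+2$.
Then for every $y\in Y$, the subsheaf $D_y\subset\cS_{C_y}$ generated by $\cK_y$ is a line bundle of positive degree.
\end{Lemma}
\begin{proof}
Write $\cS=\cS_{C_y}$, and suppose that $D_y$ has rank two.
Let $L\subset\cS$ be the line subbundle obtained by saturating a non-zero section.
Then both $L$ and $\cS/L$ have non-zero sections.
Their degrees are thus non-negative, and by \eqref{eqn: det} the sum of the degrees is at most $2g-2$.
Applying \eqref{eqn: clifford} to each gives
\[
k\le h^0(L)+h^0(\cS/L)\le\tfrac12(2g-2)+2=g+1,
\]
a contradiction.
So $D_y$ is torsion-free of rank one.
It has positive degree because it has at least two independent sections.
\end{proof}

\begin{Proposition}\label{prop: integrable}
If $k\ge g+2$, then $\cK$ is closed under the Lie bracket.
\end{Proposition}
\begin{proof}
Let $v$ and $w$ be local sections of $\cK$, let $V$ and $W$ be local lifts to $\cC$, and let $\eta$ be as above.
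Then $\eta(V)$ and $\eta(W)$ vanish identically, so that
\[
\eta([V,W])=-d\eta(V,W).
\]
By Lemma \ref{lem: symplectic}, the restriction of $d\eta(V,W)$ to $C_y$ is the symplectic pairing of the sections $v_y$ and $w_y$ of $\cS_{C_y}$.
These sections lie in a common subsheaf of rank one by Lemma \ref{lem: rank one}, so their pairing is zero.
Since $[V,W]$ is a lift of $[v,w]$, we conclude that $[v,w]$ is a section of $\cK$.
\end{proof}

\subsection{The surface swept out by a leaf}

Assume now that $k\ge g+2$, and fix $y\in Y$.
By the Frobenius theorem there is a $k$-dimensional polydisc $\Lambda\subset Y$ through $y$ whose tangent bundle is $\cK|_\Lambda$.
The preimage $\cC_\Lambda=\pi^{-1}(\Lambda)$ is a connected complex manifold.
Let $\Sigma\subset F$ be the Zariski closure of $e(\cC_\Lambda)$, which is an irreducible projective variety.

\begin{Proposition}\label{prop: algebraic}
The variety $\Sigma$ is a surface.
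\end{Proposition}
\begin{proof}
Write $C=C_y$, $D=D_y$ and $Q=\Theta|_C$.
By Lemma \ref{lem: rank one}, the restriction of $e$ to $\cC_\Lambda$ has rank at most two everywhere, and it has rank exactly two at a general point $p\in C$.
Thus $\dim\Sigma\ge2$.
For the opposite inequality we estimate $h^0(\Sigma,\Theta^n)$.

Let $s$ be a non-zero section of $\Theta^n$ on $\Sigma$.
Then $e^*s$ is a non-zero section on $\cC_\Lambda$, and so it vanishes to some finite order $m\ge0$ along $C$.
The normal bundle of $C$ in $\cC_\Lambda$ is $\cK_y\otimes\cO_C$.
The leading term of $e^*s$ is therefore a non-zero element
\[
s_m\in H^0(C,Q^n)\otimes\Sym^m\cK_y^\vee,
\]
which we regard as a polynomial map $\cK_y\to H^0(C,Q^n)$.
We claim that there is a section $\varphi\in H^0(C,Q^n\otimes D^{-m})$ such that
\begin{equation}\label{eqn: leading}
s_m(v)=\varphi\cdot v^m\qquad\text{for all }v\in\cK_y\subset H^0(C,D).
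\end{equation}

Near $p$ the map $e|_{\cC_\Lambda}$ has constant rank.
It therefore factors as a submersion onto a smooth germ of surface $U\subset F$, in which $C$ is cut out by a coordinate $z$.
Near $p$ the normal bundle of $C$ in $U$ is $D$, and the leading term of $e^*z$ is $v\mapsto dz(v)$.
Write $s|_U=z^{m'}u$ with $u|_C\not\equiv0$.
Then $e^*s$ has order $m'$ and leading term $v\mapsto u|_C\cdot dz(v)^{m'}$ near $p$.
Hence $m'=m$, and the meromorphic section $\varphi=s_m(v)/v^m$ of $Q^n\otimes D^{-m}$ is independent of $v\ne0$ near $p$.
By the identity theorem it is independent of $v$ on all of $C$.
Finally, $\varphi$ has no poles, since the sections $v$ generate $D$.
This proves the claim.

Now filter $H^0(\Sigma,\Theta^n)$ by the order of vanishing of $e^*s$ along $C$.
By \eqref{eqn: leading}, the $m$-th graded piece injects into $H^0(C,Q^n\otimes D^{-m})$.
As $\deg D>0$, this space has dimension at most $n\deg Q+1$, and it vanishes for $m>n\deg Q$.
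Thus
\[
h^0(\Sigma,\Theta^n)\le(n\deg Q+1)^2.
\]
Since $\Theta$ is ample, $\dim\Sigma\le2$.
\end{proof}

\begin{Corollary}\label{cor: surface}
Let $S\to\Sigma$ be a projective resolution of singularities.
For all $y'\in\Lambda$ outside of a proper analytic subset, $C_{y'}$ embeds in $S$ and
\[
-K_S\cdot C_{y'}\ge k-g+1.
\]
In particular $S$ is birationally ruled.
\end{Corollary}
\begin{proof}
The map $e$ lifts to a meromorphic map $\cC_\Lambda\dashrightarrow S$.
Its indeterminacy locus has dimension at most $k-1$, so the image of this locus under the proper map $\pi$ is a proper analytic subset of $\Lambda$.
For $y'$ outside of this subset the lift is holomorphic near $C_{y'}$.
It embeds $C_{y'}$, because its composition with $S\to F$ does.

The inclusion $\cK_{y'}\subset H^0(N_{C_{y'}/F})$ factors through $H^0(N_{C_{y'}/S})$, so the latter space has dimension at least $k>g$.
It follows that $C_{y'}^2\ge k+g-1$, and the stated inequality follows from the adjunction formula.
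The curve $C_{y'}$ is nef and has negative intersection with $K_S$.
Hence all plurigenera of $S$ vanish, and $S$ is birationally ruled by Enriques' theorem.
\end{proof}

\section{Moduli of short isotropic curves}\label{sec: moduli}

\subsection{Curves of positive anticanonical degree on rational surfaces}

Every curve embeds in some rational surface.
We now show that a constant lower bound on $-K_S\cdot C$ already imposes about $g$ conditions on its moduli.

\begin{Proposition}\label{prop: rational}
Consider the curves $C$ of genus $g$ and gonality at least four which embed in a smooth projective rational surface $S$ with $-K_S\cdot C\ge16$.
Their moduli lie in a countable union of closed subvarieties of $M_g$ of dimension at most $2g$.
\end{Proposition}
\begin{proof}
If $E\subset S$ is a $(-1)$-curve with $C\cdot E\le1$, then contracting $E$ maps $C$ isomorphically onto its image and does not decrease $-K_S\cdot C$.
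We may therefore assume that $C\cdot E\ge2$ for all $(-1)$-curves $E$.
Set $c=-K_S\cdot C\ge16$.
Then $C^2=2g-2+c$, and in particular $C$ is nef.

We first show that $2K_S+C$ is nef.
By the cone theorem and the classification of extremal rays on surfaces \cite[\S1.3--1.4]{KM98}, it suffices to test this on three kinds of curves.
On a $(-1)$-curve $E$ the degree is $C\cdot E-2\ge0$.
On a fiber $f$ of a $\PP^1$-bundle $S\to\PP^1$ it is $C\cdot f-4$, which is non-negative by the assumption on the gonality.
On a line in $S=\PP^2$ it is $\deg C-6$, which is non-negative because $3\deg C=c\ge16$.
So $2K_S+C$ is nef, and consequently
\begin{equation}\label{eqn: adjoint}
0\le(2K_S+C)^2=4K_S^2-3c+2g-2.
\end{equation}

Next we compute the dimension of $H^1(T_S(-\log C))$, the space of first order deformations of the pair $(S,C)$.
We use the exact sequences
\begin{gather*}
0\to T_S(-C)\to T_S(-\log C)\to T_C\to0,\\
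0\to T_S(-\log C)\to T_S\to N_{C/S}\to0.
\end{gather*}
As $S$ is rational we have $h^0(K_S+C)=g>0$.
Thus $T_S(-C)\cong\Omega^1_S(-K_S-C)$ embeds in $\Omega^1_S$ and has no sections, and the first sequence gives $H^0(T_S(-\log C))=0$.
We have $H^1(N_{C/S})=0$ for reasons of degree, and $H^2(T_S)=0$ since $S$ is rational.
So the second sequence gives $H^2(T_S(-\log C))=0$.
By Riemann--Roch, $\chi(N_{C/S})=g-1+c$ and $\chi(T_S)=2K_S^2-10$.
Using \eqref{eqn: adjoint} we obtain
\[
h^1(T_S(-\log C))=g+9+c-2K_S^2\le2g+8-\frac c2\le2g.
\]

Stratifying flag Hilbert schemes, we can arrange the pairs $(S,C)$ under consideration into countably many smooth families over smooth irreducible varieties.
In each family, the Kodaira--Spencer map of the curves factors through $H^1(T_S(-\log C))$.
It thus has rank at most $2g$, and the image of the base in $M_g$ has dimension at most $2g$.
\end{proof}

\subsection{The dimension bound}

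We can now combine the results of Section \ref{sec: isotropic} with Proposition \ref{prop: rational}.

\begin{Theorem}\label{thm: main}
Let $Y$ be an irreducible component of $I_g$.
Then either $\dim\mu(Y)\le2g$ or $\mu(Y)\subset T_g$.
\end{Theorem}
\begin{proof}
Suppose that $\dim\mu(Y)\ge2g+1$ and that $\mu(Y)\not\subset T_g$.
The group $\PGL_4$ acts on $Y$ with finite stabilizers and preserves the fibers of $\mu$, so $\dim Y\ge2g+16$.
Replace $Y$ by a dense open subset which is smooth, on which $\cK$ is a subbundle as in Section \ref{sec: foliation}, and on which every fiber of $\mu$ has dimension $\dim Y-\dim\mu(Y)$.
By \eqref{eqn: corank} the rank of $\cK$ satisfies $k\ge g+16$.

Let $Z\subset M_g$ be the union of $T_g$, the subvarieties of Proposition \ref{prop: rational}, and the closures of the loci of covers of degree at least two of irrational curves.
This is a countable union of closed subsets, and by \eqref{eqn: covers} and our assumptions none of them contains $\mu(Y)$.
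We may therefore choose $y\in Y$ with $\mu(y)\notin Z$.
Let $\Lambda$ be the local leaf through $y$, and let $S$ be the surface of Corollary \ref{cor: surface}.

Each of the closed subsets making up $Z$ pulls back to a proper analytic subset of $\Lambda$, as it misses $y$.
By the Baire category theorem there is a dense set of $y'\in\Lambda$ such that $\mu(y')\notin Z$ and $C_{y'}$ embeds in $S$ with
\[
-K_S\cdot C_{y'}\ge k-g+1\ge17.
\]
By the definition of $Z$, the surface $S$ cannot be rational.
Being birationally ruled, it admits a morphism onto a curve $\Gamma$ of positive genus, all of whose fibers are unions of rational curves.
For $y'$ as above, the induced map $C_{y'}\to\Gamma$ is non-constant, and it has degree one because $\mu(y')\notin Z$.
Thus $C_{y'}\cong\Gamma$ for a dense set of $y'$, and $\mu$ is constant on $\Lambda$.

It follows that the fibers of $\mu$ have dimension at least $k$.
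Then $\dim\mu(Y)\le\dim Y-k\le g$ by \eqref{eqn: corank}, which contradicts our assumption.
\end{proof}

\section{Applications and outlook}\label{sec: applications}

\subsection{Hilbert schemes of space curves}

We begin with the examples which show that our bound is optimal.
They lie on the tangent surface of the twisted cubic.

\begin{Proposition}\label{prop: sharp}
If $g\ge12$ is even, then $T_g\subset O_g$.
\end{Proposition}
\begin{proof}
Write $g=2m-2$ with $m\ge7$.
Identify $\PP^1$ and $\PP^3$ with the spaces of binary linear and cubic forms, and consider
\[
\nu:\PP^1\times\PP^1\to\PP^3,\qquad\nu(p,q)=p^2q.
\]
This map is injective.
Its differential is injective off the diagonal, and has a one-dimensional kernel at each point of the diagonal.
Let $a(p)$ be the plane of cubics divisible by $p$.
It contains $p^2q$ as well as every derivative $2pp'q+p^2q'$.
Hence $(\nu,a)$ is a map $\PP^1\times\PP^1\to F$ under which $\alpha$ pulls back to zero.
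The plane $a(p)$ is given by evaluation at the root of $p$, so $a$ has degree three, and $\Theta$ pulls back to $\cO(2,1)\otimes\cO(3,0)=\cO(5,1)$.

Let $C$ be a general member of the very ample system $|\cO(m,3)|$.
It is a general trigonal curve of genus $g$.
Passing through a given point with a given tangent direction imposes two conditions on $C$.
As the diagonal is one-dimensional, $C$ is nowhere tangent to the kernel of $d\nu$, and so $\nu$ embeds $C$.
The embedding is non-degenerate since $\cO(2-m,-2)$ has no sections.

The isotropic lift $(\nu,a)|_C$ exhibits $Q=\cO_C(5,1)$ as a quotient of $N_C$.
By adjunction $K_C\otimes Q^{-1}=\cO_C(m-7,0)$, which has a non-zero section.
So $H^1(Q)\ne0$, and hence $H^1(N_C)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: obstructed}]
By Lemma \ref{lem: lift}, $O_g$ is contained in the closure of $\mu(I_g)$.
Since $I_g$ has finitely many components, Theorem \ref{thm: main} shows that $O_g$ lies in the union of $T_g$ and a closed subset of dimension at most $2g$.
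This proves the first two assertions, and the third follows from Proposition \ref{prop: sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: harris}]
The image of $\cH$ has dimension at least $2g+2$, so it is not contained in $O_g$.
A general point of $\cH$ therefore satisfies $H^1(N_C)=0$.
The Hilbert scheme is smooth there, of dimension $\chi(d,g,3)=4d$.
\end{proof}

We also obtain the expected bound on the number of moduli of smooth space curves, for every component and for all $\rho\ge4-g$.

\begin{Corollary}
The curves of genus $g$ which admit a non-degenerate embedding of degree $d$ in $\PP^3$ have codimension at least $\min\{-\rho(g,3,d),\,g-4\}$ in $M_g$.
\end{Corollary}
\begin{proof}
Let $\cH$ be a component of $\cH_{d,g,3}$ whose image has codimension less than $g-4$.
By Theorem \ref{thm: harris} and \eqref{eqn: chi}, this image has dimension at most $4d-15=3g-3+\rho(g,3,d)$.
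\end{proof}

\subsection{Components of excess dimension in larger projective spaces}

Series residual to gonal pencils are a familiar source of additional components of Hilbert schemes \cite{MS89,Kee26}.
We will use the residual of twice the pencil.
To control it we need a theorem of Pflueger \cite{Pfl17}, which implies that a general $k$-gonal curve of genus $g$ has no $g^r_d$ with $g-d+r>0$ if
\[
\rho(g,r-\ell,d)-\ell k<0\qquad\text{for all }0\le\ell\le r.
\]

\begin{proof}[Proof of Theorem \ref{thm: half}]
Let $k=\lfloor(g+3)/4\rfloor$, so that $k\ge3$ and $4k-3\le g\le4k$.
Let $C$ be a general $k$-gonal curve, with pencil $A$.
For series of dimension $3$ and degree $2k+2$, the four numbers in Pflueger's criterion are
\[
8k-3g-4,\qquad5k-2g,\qquad2k+2-g,\qquad2-k.
\]
All are negative, so $C$ has no $g^3_{2k+2}$.
Thus $h^0(A^2)=h^0(A^2(p+q))=3$ for all $p,q\in C$.
By Riemann--Roch, $L=K_C\otimes A^{-2}$ is very ample, and embeds $C$ as a curve of degree $d=2g-2-2k$ in $\PP^r$ with $r=g-2k+1$.

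As $C$ and a basis of $H^0(L)$ vary, these curves fill out an irreducible subset of $\cH_{d,g,r}$ of dimension at least $2g+2k-5+\dim\PGL_{r+1}$.
Let $\cH$ be a component containing it.
We have $\rho(g,r,d)=g-3(r+1)=6k-2g-6$, so \eqref{eqn: chi} gives
\[
\dim\cH-\chi(d,g,r)\ge(2g+2k-5)-(g+6k-9)=g-4k+4>0.
\]
The closure of the image of $\cH$ contains the $k$-gonal locus, whose codimension is $g-2k+2\le g/2+2$.
\end{proof}

\subsection{Outlook}

An obstructed curve in $\PP^r$ still lifts to an isotropic curve in the variety of point-hyperplane flags, and Lemma \ref{lem: symplectic} holds with the same proof.
However, the symplectic normal bundle then has rank $2r-4$.
For $r\ge4$ it can have many more than $g+1$ sections without their pairings vanishing, and our proof of integrability breaks down.
Theorem \ref{thm: half} suggests what the optimal statement might be.

\begin{Question}
Is there a constant $c$ such that, for all $d$, $g$ and $r$, every component of $\cH_{d,g,r}$ whose image in $M_g$ has codimension less than $g/2-c$ has the expected dimension?
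\end{Question}

In the examples of Theorem \ref{thm: half}, the dimension $r$ grows with the genus.
They therefore leave room for an analogue of Theorem \ref{thm: harris} in any fixed projective space.

\begin{Question}
For fixed $r\ge4$, does Harris's conjecture hold with $\beta(g)=g-5$ for all sufficiently large $g$?
\end{Question}

\end{document}
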